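# Free Actions on Products of Spheres of Comparable Dimensions

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper is concerned with free actions of the group $G=(\mathbb Z/p)^r$ on a product of spheres $S^{n_1}\times\dots\times S^{n_k}$, where $n_1\le\dots\le n_k$. If all the dimensions are odd, then $(\mathbb Z/p)^k$ acts freely by rotations. The *rank conjecture* asserts that $r\le k$ for every free action (see [BC], [AB]).

The conjecture was proved by Smith [S] for $k=1$ and by Heller [He] for $k=2$. For $p=2$ it follows from VandeBogert's recent proof [V] of Carlsson's conjecture for elementary abelian 2-groups.

For odd $p$ and arbitrary $k$, the known results restrict either the prime or the dimensions. Hanke [Ha] proved the conjecture for $p>3(n_1+\dots+n_k)$. The case of equal dimensions is due to Carlsson [C2] and Adem–Browder [AB]. The result closest to ours is that of Okutan and Yalçın [OY], who treat dimensions which are large compared with $G$, $k$ and a fixed bound for the differences $n_i-n_j$. For a fixed odd $p$ and $k\ge3$, these theorems cover a set of dimension vectors of density zero.

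We prove the conjecture on a set of density one, for all primes at once. *For every $k$ there is a constant $C_k$, independent of $p$, such that the rank conjecture holds whenever*
$$n_1\ge C_k\,n_k^{1-1/k}.$$
Nothing is assumed about the action on cohomology. In particular, if the ratio $n_k/n_1$ is bounded, then at most finitely many dimension vectors can give counterexamples. We also find the largest rank of a free action, for every $p$, on almost every product of spheres. We do not prove the conjecture in full: small or very widely spread dimensions are not covered, and $C_k$ is not computed.

The starting point is the principle that a free action of rank $r$ should force the Poincaré polynomial to have an approximate zero of order $r$ at $-1$. This is an approximate form of the Herzog–Kühl equations [HK]. For small primes the usual counting argument breaks down, because $p$ classes of the same parity can cancel each other. We show that the Milnor operations prevent such a cancellation across a long gap in cohomology. The Poincaré polynomial is then replaced by a polynomial which depends on the action, and we bound the order of its zero by means of a cobar construction. Our use of Steenrod operations is in the spirit of Carlsson [C1] and Dwyer–Wilkerson [DW].

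The paper is organized as follows. In Section 1 we attach an Euler characteristic to a complex of $G$-modules. Section 2 gives a condition for its additivity, and in Section 3 we verify this condition for truncated cochain complexes. In Section 4 we construct the limit polynomial of a sequence of actions, and in Section 5 we bound its order of vanishing. Section 6 derives the consequences of freeness. Section 7 treats large primes. In Section 8 we prove the main results.

## 1. Complexes of $G$-modules

**1.1.** In Sections 1–7 the prime $p$ is odd and $r\ge1$. Cohomology has coefficients in $\mathbb F=\mathbb F_p$. We write
$$R=H^*(G)=S\otimes\Lambda(a_1,\dots,a_r),\qquad S=\mathbb F[t_1,\dots,t_r],$$
where $\deg a_i=1$ and $\deg t_i=2$. Thus $\dim R^i=\binom{i+r-1}{r-1}$. Let $\mathfrak a=(a_1,\dots,a_r)$, and put $\overline H=H/\mathfrak aH$ for a graded $R$-module $H$. Let $K$ be the ring obtained from $S$ by inverting all nonzero homogeneous elements, and put $H_K=H\otimes_SK$.

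For a finitely generated graded $S$-module $N$ and an integer $x$, set
$$\chi(N)=\operatorname{rank}N^{\rm even}-\operatorname{rank}N^{\rm odd},\qquad \sigma_x(N)=\sum_{i\le x}(-1)^i\dim N^i .$$
By the theory of Hilbert polynomials,
$$\sigma_x(N)=\chi(N)\,\frac{x^r}{2^r\,r!}+O(x^{r-1})\qquad(x\to\infty).\tag{1}$$

Let $\mathcal D$ be the derived category of complexes of $\mathbb FG$-modules with finite dimensional total cohomology. For $M\in\mathcal D$ we put $\beta(M)=\dim H^*(M)$ and denote by $H_G(M)$ the hypercohomology of $G$ with coefficients in $M$. It is a finitely generated graded $R$-module.

**Definition 1.1.** For $M\in\mathcal D$ we put $\chi(M)=\chi(\overline{H_G(M)})$ and $\sigma_x(M)=\sigma_x(\overline{H_G(M)})$.

**Example 1.2.** If $M$ is the trivial module $\mathbb F$ placed in degree $d$, then $\chi(M)=(-1)^d$. On the other hand, $\chi(\mathbb FG)=0$. Hence $\chi$ is not additive on exact triangles in general.

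**1.2.** Since $G$ is a $p$-group, every $M\in\mathcal D$ is an iterated extension of $\beta(M)$ shifted copies of $\mathbb F$, placed in the degrees of a basis of $H^*(M)$. Therefore $H_G(M)$ has a filtration with $\beta(M)$ quotients, each of which is a subquotient of the corresponding shift of $R$.

**Lemma 1.3.** *Suppose that $H^i(M)=0$ for $i<0$, and let $N$ be a graded $S$-subquotient of $H_G(M)$. Then $\dim N^x\le\beta(M)\dim R^x$. If $N$ is annihilated by a nonzero element $f\in S$ of degree $e$, then*
$$\sum_{i\le x}\dim N^i\le e\,\beta(M)\dim R^x .$$

*Proof.* Using the filtration, we may assume that $N=N_1/N_2$, where $N_2\subset N_1$ are submodules of a copy of $R$ shifted upwards. The first assertion follows because $\dim R^i$ is nondecreasing. If $fN_1\subset N_2$, then $\dim N^i\le\dim N_1^i-\dim N_1^{i-e}$, since $f$ is not a zero divisor in $R$. It remains to sum over $i\le x$. ∎

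**Lemma 1.4.** *Suppose that $H_G(M)_K$ is a free $R_K$-module. Then $|\chi(M)|\le\beta(M)$, and $\chi(M\otimes M')=\chi(M)\chi(M')$ for every $M'\in\mathcal D$.*

*Proof.* We have $2^r\operatorname{rank}\overline{H_G(M)}=\operatorname{rank}_SH_G(M)\le2^r\beta(M)$, which gives the inequality. Consider the cup product
$$H_G(M)_K\otimes_{R_K}H_G(M')_K\to H_G(M\otimes M')_K .$$
By freeness, both sides take exact triangles in $M'$ to long exact sequences. The map is an isomorphism for $M'=\mathbb F$, and hence for all $M'$. Now reduce modulo $\mathfrak a$. ∎

## 2. Milnor modules

**2.1.** We recall from [M] that the operations $Q_j$, of degree $2p^j-1$, are primitive elements of the Steenrod algebra. With a suitable choice of signs, they act on $R$ as derivations with $Q_ja_i=t_i^{p^j}$ and $Q_jt_i=0$.

**Definition 2.1.** A *Milnor module* is a graded $R$-module $H$ with linear operators $Q_0,\dots,Q_{r-1}$ of the above degrees, such that
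$$Q_j(\xi h)=Q_j(\xi)h+(-1)^{\deg\xi}\,\xi\,Q_j(h),\qquad \xi\in R,\ h\in H.$$
No relations between the operators are required. An exact triangle $M'\to M\to M''$ in $\mathcal D$ is a *Milnor triangle* if $H_G(M')$, $H_G(M)$, $H_G(M'')$ have structures of Milnor modules for which the maps of the long exact sequence commute with the $Q_j$ up to sign.

Let $\Delta=\det(t_i^{p^j})$, where $1\le i\le r$ and $0\le j<r$. This is a nonzero homogeneous element of $S$.

**Proposition 2.2.** *Let $H$ be a Milnor module.*

(i) *If $H'\subset H$ is a submodule stable under the $Q_j$, then the kernel of $\overline{H'}\to\overline H$ is annihilated by $\Delta^r$.*

(ii) *The $R_K$-module $H_K$ is free.*

*Proof.* The operators $Q_j$ are $S$-linear, and $Q_ja_l+a_lQ_j=t_l^{p^j}$. Combining them with the cofactors of the matrix $(t_i^{p^j})$, we obtain $S$-linear operators $\partial_1,\dots,\partial_r$ with
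$$\partial_ia_l+a_l\partial_i=\delta_{il}\Delta .$$
Put $\Pi=\partial_1\cdots\partial_r\,a_r\cdots a_1$. Clearly $\Pi(\mathfrak aH)=0$. Moving $a_r,\dots,a_1$ successively to the left, we find that
$$\Pi h\equiv\Delta^rh\pmod{\mathfrak aH'}\qquad\text{for }h\in H'.$$
If $h\in H'\cap\mathfrak aH$, this gives $\Delta^rh\in\mathfrak aH'$, which proves (i).

To prove (ii), lift a homogeneous $K$-basis of $\overline H_K$ to $H_K$. Since $\mathfrak a$ is nilpotent, we obtain a surjection of a free $R_K$-module onto $H_K$. If its kernel is nonzero, then it contains a nonzero element annihilated by $\mathfrak a$. This means that $a_r\cdots a_1h=0$ for some $h\in H_K$ not lying in $\mathfrak aH_K$. Then $\Pi h=0$, and so $\Delta^rh\in\mathfrak aH_K$, a contradiction. ∎

**2.2.** Milnor triangles have the additivity property which fails in Example 1.2.

**Proposition 2.3.** *For a Milnor triangle $M'\to M\to M''$ one has $\chi(M)=\chi(M')+\chi(M'')$. If the three complexes have no cohomology in negative degrees, then*
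$$|\sigma_x(M)-\sigma_x(M')-\sigma_x(M'')|\le Cx^{r-1}\qquad\text{for all }x\ge1,$$
*where $C$ depends only on $p$, $r$, $\beta(M')$ and $\beta(M'')$.*

*Proof.* The long exact sequence breaks into short exact sequences of Milnor modules
$$0\to I'\to H_G(M')\to I\to0,\qquad 0\to I\to H_G(M)\to I''\to0,$$
$$0\to I''\to H_G(M'')\to I'[1]\to0 .$$
After reduction modulo $\mathfrak a$ they remain right exact. By Proposition 2.2, the kernels on the left are annihilated by $\Delta^r$. By Lemma 1.3, $\sigma_x$ is therefore additive on each reduced sequence up to an error of the required size. Moreover, $|\sigma_x(\overline{I'})+\sigma_x(\overline{I'}[1])|$ is the dimension of $\overline{I'}$ in degree $x+1$, which is bounded by the same lemma. This proves the inequality.

For the first assertion, shift the triangle by an even integer into nonnegative degrees, let $x\to\infty$, and use (1). ∎

## 3. Truncated cochain complexes

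**3.1.** By a *$G$-spectrum* we mean a spectrum with an action of $G$, that is, a functor from $BG$ to the $\infty$-category of spectra. Let $\mathbf H$ be the Eilenberg–MacLane spectrum of $\mathbb F$. We identify complexes of $\mathbb FG$-modules with $\mathbf H$-modules in $G$-spectra (see [L], 7.1.2). Then $H^i(M)=\pi_{-i}M$ and $H^i_G(M)=\pi_{-i}M^{hG}$.

For any $G$-spectrum $M$, denote by $M_{\le v}$ and $M_{[u,v]}$ the Postnikov truncations which retain the groups $\pi_{-i}$ with $i\le v$ and with $u\le i\le v$, respectively. There are natural maps $M\leftarrow M_{\le v}\to M_{[u,v]}$. These constructions are functorial for all maps of $G$-spectra, whether $\mathbf H$-linear or not.

Let $T$ be a $G$-spectrum with finite dimensional cohomology. Its cochain complex $C(T)\in\mathcal D$ is the function spectrum $F(T,\mathbf H)$. A $G$-space $X$ is regarded as the $G$-spectrum $\Sigma^\infty X_+$.

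**Definition 3.1.** An integer $u$ is a *cut* for $T$ if $H^i(T)=0$ whenever $|i-u|\le2p^{r-1}$.

**Proposition 3.2.** (i) *If $u<v$ are cuts for $T$, then $H_G(C(T)_{[u,v]})$ is a Milnor module.*

(ii) *If $u<v<v'$ are cuts for $T$, then $C(T)_{[u,v]}\to C(T)_{[u,v']}\to C(T)_{[v,v']}$ is a Milnor triangle.*

(iii) *If $T'\to T\to T''$ is a cofiber sequence and $u<v$ are cuts for all three terms, then $C(T'')_{[u,v]}\to C(T)_{[u,v]}\to C(T')_{[u,v]}$ is a Milnor triangle.*

*Proof.* Let $M=C(T)$, and let $Q\colon\mathbf H\to\Sigma^e\mathbf H$ be one of $Q_0,\dots,Q_{r-1}$. It induces a map of $G$-spectra $M\to\Sigma^eM$, and hence a map
$$M_{[u,v]}\to(\Sigma^eM)_{[u,v]}=\Sigma^e(M_{[u+e,v+e]}).$$
Since $u$ and $v$ are cuts, the natural map $M_{[u,v]}\to M_{[u+e,v+e]}$ is an equivalence. We thus get a map $Q\colon M_{[u,v]}\to\Sigma^e(M_{[u,v]})$, and an operator on $H_G(M_{[u,v]})$.

Let us check the Leibniz rule. Primitivity of $Q$ means that the action $\mu\colon\mathbf H\wedge M\to M$ satisfies
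$$Q\mu\simeq\mu(Q\wedge1)+\mu(1\wedge Q).\tag{2}$$
Any map $\mathbf H\wedge M\to N$ of $G$-spectra lifts, uniquely up to homotopy, to a map $\mathbf H\wedge M_{\le v}\to N_{\le v}$, because $\mathbf H$ is connective. This lift descends, again uniquely, to a map $\mathbf H\wedge M_{[u,v]}\to N_{[u,v]}$. Indeed, $\mathbf H\wedge M_{\le u-1}$ has homotopy only in degrees $>-u$, while $N_{[u,v]}$ has none in these degrees.

Apply this with $N=\Sigma^eM$ to the three terms of (2). By uniqueness, the resulting maps are the corresponding composites of the truncated $\mu$ and $Q$. Hence (2) holds for $M_{[u,v]}$. Passing to homotopy fixed points gives (i).

The sequence in (ii) is a cofiber sequence. So is the sequence in (iii), because the cohomology of all three terms vanishes near $u$ and $v$. All the constructions above are functorial, so $Q$ defines a map from each of these cofiber sequences to its $e$-fold suspension. This proves (ii) and (iii). ∎

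## 4. The limit polynomial

**4.1.** We say that a space $X$ has *type* $\mathbf n=(n_1,\dots,n_k)$, where $1\le n_1\le\dots\le n_k$, if the ring $H^*(X)$ is isomorphic to $H^*(S^{n_1}\times\dots\times S^{n_k})$. We put $n=n_1+\dots+n_k$.

In Sections 4–6 we fix $p$, $r$, $k$ and a sequence of $G$-spaces $X=X(\nu)$ of types $\mathbf n=\mathbf n(\nu)$, with $n_1\to\infty$. The actions need not be free. We also fix a nonprincipal ultrafilter on the set of indices $\nu$. All limits and estimates are taken along it, and the index is omitted. In particular, a bounded sequence of integers is regarded as a constant.

Let $L\subset\mathbb Z^k$ be the subgroup of those $\mathbf m$ for which $\mathbf m\cdot\mathbf n$ is bounded. The group $\Gamma=\mathbb Z^k/L$ is free abelian. It is totally ordered: the class of $\mathbf m$ is positive if $\mathbf m\cdot\mathbf n\to+\infty$. Let $w_1,\dots,w_k$ be the classes of the basis vectors, and let $\Gamma_+$ be the monoid which they generate.

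Let $\lambda$ be the orthogonal projection of $\mathbf n$ to $L^\perp\subset\mathbb R^k$. We regard $\lambda$ as a homomorphism $\Gamma\to\mathbb R$, depending on $\nu$. The vector $\mathbf n-\lambda$ is bounded, so $\lambda(w_i)=n_i+O(1)$.

In particular, some homomorphism $\Gamma\to\mathbb R$ is positive on all the $w_i$. It follows that every $w\in\Gamma_+$ has finitely many preimages in $\mathbb N^k$, and that $0$ has only one. Hence the ring $\mathbb Z[[\Gamma_+]]$ of formal series $\sum c_wq^w$ is well defined, and every series with constant term 1 is invertible in it.

**4.2.** We now group the cohomology into clusters indexed by $\Gamma_+$.

**Definition 4.1.** A sequence $T$ of $G$-spectra is *admissible* if $\dim H^*(T)$ is bounded and, for some fixed finite set $W\subset\Gamma_+$, the cohomology of $T$ lies in degrees at a bounded distance from $\lambda(W)$.

The sequence $X$ is admissible, and admissibility is preserved by shifts, cofibers and smash products.

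For $w\ne w'$ the distance between $\lambda(w)$ and $\lambda(w')$ tends to infinity. So for each $w\in\Gamma_+$ we can choose cuts $u<v$ at a bounded distance from $\lambda(w)$ which enclose exactly the cohomology of $T$ at a bounded distance from $\lambda(w)$. Put $C(T)_w=C(T)_{[u,v]}$. By Propositions 3.2 and 2.2, Lemma 1.4 applies to this complex. Thus
$$|\chi(C(T)_w)|\le\beta(C(T)_w).\tag{3}$$
In particular, $c_w(T)=\chi(C(T)_w)$ is a constant.

**Definition 4.2.** The *limit polynomial* of $T$ is $c(T)=\sum_wc_w(T)q^w\in\mathbb Z[\Gamma_+]$.

Since $C(X)_0=\mathbb F$, the constant term of $c(X)$ is 1.

**Proposition 4.3.** *The limit polynomial is additive on cofiber sequences of admissible sequences, and $c(T\wedge T')=c(T)c(T')$.*

*Proof.* Additivity follows from Propositions 3.2 (iii) and 2.3.

Truncation at the cuts gives finite filtrations of $C(T)$ and $C(T')$, indexed by the ordered group $\Gamma$, with quotients $C(T)_w$ and $C(T')_w$. The tensor product filtration of $C(T\wedge T')\simeq C(T)\otimes C(T')$ has quotients
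$$\bigoplus_{w'+w''=w}C(T)_{w'}\otimes C(T')_{w''}.$$
The cohomology of this quotient lies at a bounded distance from $\lambda(w)$, and the quotients occur in the order of increasing degree. Hence the quotient is $C(T\wedge T')_w$. Now apply Lemma 1.4. ∎

**Example 4.4.** Suppose that the $2^k$ partial sums of $w_1,\dots,w_k$ are distinct. Then each nonzero $C(X)_w$ is a shift of $\mathbb F$, and
$$c(X)=\prod_i\bigl(1+(-1)^{n_i}q^{w_i}\bigr).$$
In general, however, $c(X)$ depends on the action. If $\mathbb Z/p$ cyclically permutes $p$ copies of an odd-dimensional sphere, then all the intermediate cohomology groups are free modules. In this case $c(X)=1-q^{pw_1}$ rather than $(1-q^{w_1})^p$.

## 5. The order of vanishing

**5.1.** Write $c=c(X)=\sum c_wq^w$. We now use the multiplication in $H^*(X)$ to control the negative powers of $c$.

**Proposition 5.1.** *Let $b\ge2$. The coefficients of $c^{\,2-b}\in\mathbb Z[[\Gamma_+]]$ are bounded in absolute value by the corresponding coefficients of*
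$$\prod_{i=1}^k\frac{1+q^{w_i}}{(1-q^{w_i})^{b-1}} .$$

*Proof.* Let $B=X^b$. Consider the geometric cobar construction [R] of the diagonal maps $X\to B\leftarrow X$. This is a cosimplicial $G$-space with $X\times B^i\times X$ in degree $i$. Let $T_l$ be the $l$-th partial totalization of its suspension spectrum.

The fiber of $T_i\to T_{i-1}$ is the $i$-fold desuspension of the total fiber of the cube of codegeneracies (see [BK], X.6, and [L], 1.2.4). Each codegeneracy omits one factor $B$. So this fiber is
$$\Sigma^{-i}\,X_+\wedge\widetilde B^{\wedge i}\wedge X_+,$$
where $\widetilde B$ is the fiber of the map from $\Sigma^\infty B_+$ to the sphere spectrum. Thus $T_l$ is admissible for each fixed $l$, and Proposition 4.3 gives
$$c(T_l)=c^2\sum_{i=0}^l(1-c^b)^i .$$
Fix $w\in\Gamma_+$, and choose $l$ greater than $m_1+\dots+m_k$ for all preimages $\mathbf m\in\mathbb N^k$ of $w$. Then $c_w(T_l)$ is the coefficient of $q^w$ in $c^{2-b}$. By (3), it suffices to estimate $\beta(C(T_l)_w)$.

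Put $A=H^*(X)=\bigotimes_i\mathbb F[x_i]/(x_i^2)$ and $E=A^{\otimes b}$. Grade these algebras by $\mathbb N^k$, giving $x_i$ the $i$-th basis vector as its multidegree. The finite tower $T_l\to\dots\to T_0$ gives a spectral sequence converging to $H^*(T_l)$. Its first term is the part $i\le l$ of the normalized bar complex
$$A\otimes(E/\mathbb F)^{\otimes i}\otimes A .$$
An element of multidegree $\mathbf m$ in the $i$-th column has total degree $\mathbf m\cdot\mathbf n-i$, and necessarily $i\le m_1+\dots+m_k$. Only finitely many multidegrees occur, and those which contribute to $C(T_l)_w$ are the preimages of $w$. In these multidegrees the restriction $i\le l$ removes nothing. Therefore
$$\beta(C(T_l)_w)\le\sum_{\mathbf m\mapsto w}\dim\operatorname{Tor}^E(A,A)_{\mathbf m}.$$

The module $A$ is free of rank one over the first tensor factor of $E$. Hence
$$\operatorname{Tor}^E(A,\mathbb F)\cong\operatorname{Tor}^{A^{\otimes(b-1)}}(\mathbb F,\mathbb F),$$
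and the multigraded Poincaré series of this space is $\prod_i(1-y_i)^{1-b}$. Finally, the second argument $A$ has a filtration by copies of $\mathbb F$ whose multidegrees are counted by $\prod_i(1+y_i)$. This gives the required bound. ∎

**5.2.** Let $U\subset\operatorname{Hom}(\Gamma,\mathbb C)$ be the set of those $\theta$ for which $\operatorname{Re}\theta(w_i)>0$ for all $i$. It is a nonempty open convex cone.

**Theorem 5.2.** *There are an integer $j$ with $0\le j\le k$ and a number $\varepsilon>0$ such that, for every real $\theta\in U$,*
$$\Bigl|\sum_wc_w\,\theta(w)^j\Bigr|\ge\varepsilon\,\bigl(\min_i\theta(w_i)\bigr)^j .$$

*Proof.* Consider the entire function $f(\theta)=\sum_wc_we^{-\theta(w)}$. Apply Proposition 5.1 with $b=k+3$. For $\theta\in U$, the series $c^{-k-1}$ converges absolutely after the substitution $q^w=e^{-\theta(w)}$, and its product with $f(\theta)^{k+1}$ is 1. Consequently
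$$|f(\theta)|^{k+1}\ge2^{-k}\prod_i\bigl(1-e^{-\operatorname{Re}\theta(w_i)}\bigr)^{k+2}.\tag{4}$$
In particular, $f$ has no zeros in $U$.

Let $j$ be the least integer for which the form $P(\theta)=\sum_wc_w\theta(w)^j$ is not identically zero. Then $s^{-j}f(s\theta)\to(-1)^jP(\theta)/j!$ as $s\to+0$, locally uniformly in $\theta$. Comparing with (4), we get $j(k+1)\le k(k+2)$, so that $j\le k$. By Hurwitz's theorem, $P$ has no zeros in $U$.

Fix a real $\theta_0\in U$ with $\theta_0(w_i)<1$ for all $i$. For a real $\theta\in U$ put $z_0=\min_i\theta(w_i)$. The polynomial
$$z\mapsto P\bigl(\theta+(z-z_0)\theta_0\bigr)$$
has degree $j$ and leading coefficient $P(\theta_0)$. It has no roots with $\operatorname{Re}z\ge0$, since for such $z$ the argument lies in $U$. Evaluating at $z=z_0$ gives $|P(\theta)|\ge|P(\theta_0)|\,z_0^j$. ∎

## 6. Free actions

**6.1.** By a *free $G$-space* we mean a finite dimensional free $G$-CW complex, or a topological manifold with a free continuous action. We use only the fact that $H_G^i(X)=H^i(X/G)$ vanishes for large $i$.

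If such an $X$ has type $\mathbf n$, then $H^i_G(X)=0$ for $i>n$. Indeed, let $d$ be the top degree in which $H_G(X)$ is nonzero. Above this degree, equivariant cohomology vanishes with coefficients in any finite module. So the surjection $\mathbb FG\to\mathbb F$ induces a surjection $H^d(X)\to H^d_G(X)$.

**Lemma 6.1.** *Let $\gamma_l,d_l$ be finitely many real numbers. Suppose that the values of $\sum_l\gamma_l(x-d_l)^r$ at $x=n,2n,\dots,(r+1)n$ differ from one another by at most $Cn^{r-1}$. Then*
$$\Bigl|\sum_l\gamma_ld_l^{\,j}\Bigr|\le C'n^{j-1}\qquad\text{for }0\le j<r,$$
*where $C'$ depends only on $C$ and $r$.*

*Proof.* Put $h(y)=\sum_l\gamma_l(y-d_l/n)^r$. The polynomial $h(y)-h(1)$ has degree at most $r$ and is bounded by $C/n$ at $y=1,\dots,r+1$. By interpolation, its coefficients are $O(1/n)$. Now take the coefficient of $y^{r-j}$. ∎

**6.2.** We return to the sequence of 4.1.

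**Theorem 6.2.** *If the $G$-spaces $X$ are free, then*
$$\sum_wc_w\,\lambda(w)^j=O(n^{j-1})\qquad\text{for }0\le j<r .$$

*Proof.* Let $n\le x\le(r+1)n$. By 6.1, the number $\sigma_x(C(X))$ does not depend on $x$. Applying Propositions 3.2 (ii) and 2.3 at most $2^k$ times, we get
$$\sigma_x(C(X))=\sum_w\sigma_x(C(X)_w)+O(n^{r-1}).$$

There are only finitely many isomorphism classes in $\mathcal D$ of complexes with bounded $\beta$ and with cohomology in a fixed interval. Indeed, such complexes are built by boundedly many cones, and the sets of morphisms in $\mathcal D$ are finite. Hence $C(X)_w$ is obtained from a fixed complex by raising degrees by an even integer $\lambda(w)+O(1)$. Formula (1) now gives
$$\sigma_x(C(X)_w)=c_w\,\frac{(x-\lambda(w))^r}{2^r\,r!}+O(n^{r-1}).$$
It remains to apply Lemma 6.1. ∎

## 7. Large primes

**7.1.** The gaps required in Section 3 grow with $p$. To obtain constants independent of $p$, we treat the primes $p>2^k$ separately. For them no gaps are needed.

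We use two standard facts about $A_\infty$-algebras (see [K], Sections 3 and 7).

First, $R=\operatorname{Ext}_{\mathbb FG}(\mathbb F,\mathbb F)$ carries a minimal $A_\infty$-structure $m_2,m_3,\dots$, transferred from the endomorphism algebra of a projective resolution. It may be chosen to preserve the weight induced by the grading of $\mathbb FG\cong\mathbb F[z_1,\dots,z_r]/(z_1^p,\dots,z_r^p)$.

Second, an iterated extension $M$ of $\beta$ shifts of $\mathbb F$ is represented by a twisted complex. This is a strictly triangular $\beta\times\beta$ matrix $D$ over $R$ with $\sum_l\pm m_l(D,\dots,D)=0$. The space $H_G(M)$ is the cohomology of the sum of the $\beta$ corresponding shifts of $R$, with the differential $h\mapsto\sum_l\pm m_l(D,\dots,D,h)$.

**Proposition 7.1.** *Let $p>2^k$, and let $X$ be a free $G$-space of type $\mathbf n$. Then*
$$\Bigl|\sum_i(-1)^i\,i^{\,j}\dim H^i(X)\Bigr|\le Cn^{j-1}\qquad\text{for }0\le j<r,$$
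*where $C$ depends only on $k$ and $r$.*

*Proof.* The classes $a_i$ and $t_i$ have weights $1$ and $p$. So the difference between weight and degree is divisible by $p-2$ on all of $R$. The operation $m_l$ increases this difference by $l-2$. Hence $m_l=0$ for $2<l<p$.

For $M=C(X)$ we have $\beta=2^k<p$. By triangularity, only the operations $m_l$ with $l\le\beta$ can contribute to the two formulas above, and so only $m_2$ does. We obtain a differential graded $R$-module $\Phi$ with finite dimensional cohomology. It has a basis in the degrees $d_1,\dots,d_\beta$ of a basis of $H^*(X)$, and its differential is strictly triangular in this basis.

For each $i$, the module $\Phi[t_i^{-1}]$ is semifree and acyclic, hence contractible. Therefore $\overline\Phi[t_i^{-1}]$ is acyclic, and $H^*(\overline\Phi)$ is finite dimensional. Each successive reduction modulo $t_1,\dots,t_r$ raises the top degree of nonzero cohomology by one. The last reduction lies in degrees at most $n$. Thus $H^i(\overline\Phi)=0$ for $i>n$.

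The numbers $\sigma_x$ of the graded $S$-modules $\overline\Phi$ and $H^*(\overline\Phi)$ differ by at most $\dim\overline\Phi^{\,x}$. It follows that, for $n\le x\le(r+1)n$, the expression
$$\sum_l(-1)^{d_l}\frac{(x-d_l)^r}{2^r\,r!}$$
is independent of $x$ up to an error $O(n^{r-1})$, with a constant depending only on $k$ and $r$. Now apply Lemma 6.1. ∎

## 8. Free actions on products of spheres

**8.1.** From now on $p$ is any prime. For $p=2$ we use VandeBogert's theorem ([V], Theorem A, in its Koszul dual form): *a finite complex of finitely generated free $\mathbb F_2[(\mathbb Z/2)^r]$-modules with nonzero homology has total homology of dimension at least $2^r$.* The cochain complex of a free $G$-space of type $\mathbf n$ is equivalent to such a complex. Hence $r\le k$ for $p=2$, without any restriction on $\mathbf n$.

Let $k_o$ be the number of odd integers among $n_1,\dots,n_k$.

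**Theorem 8.1.** *For every $k$ there is a constant $C_k$ with the following property. Let $p$ be a prime, and let $X$ be a free $(\mathbb Z/p)^r$-space with the mod $p$ cohomology ring of $S^{n_1}\times\dots\times S^{n_k}$, where $n_1\le\dots\le n_k$ and*
$$n_1\ge C_k\,n_k^{1-1/k}.$$

(i) *Then $r\le k$.*

(ii) *If, moreover, $p$ is odd and the $2^k$ partial sums of $n_1,\dots,n_k$ differ pairwise by at least $C_k$, then $r\le k_o$.*

*Proof.* We may assume that $p$ is odd. Note that an inequality
$$n_1^{\,j}\le Cn^{j-1}\qquad\text{with }0\le j\le k\tag{5}$$
bounds the ratio $n_1/n_k^{1-1/k}$ in terms of $C$ and $k$. For $j\ge1$ this follows from $n\le kn_k$, and for $j=0$ the inequality bounds $n$ itself.

Suppose first that $p>2^k$ and $r>k_o$. Passing to a subgroup, we may take $r=k_o+1$. Expanding $\prod_i(1+(-1)^{n_i}e^{sn_i})$ in powers of $s$, we get
$$\Bigl|\sum_i(-1)^i\,i^{\,k_o}\dim H^i(X)\Bigr|=2^{k-k_o}\,k_o!\prod_{n_i\ {\rm odd}}n_i .\tag{6}$$
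So Proposition 7.1 gives (5) with $j=k_o$ and with $C$ depending only on $k$. This proves both assertions for all $p>2^k$ at once.

Only finitely many odd primes remain, and we may fix one of them. If no constant works in (i), there is a sequence of free $(\mathbb Z/p)^{k+1}$-spaces with $n_1/n_k^{1-1/k}\to\infty$. In particular $n_1\to\infty$, so Sections 4–6 apply with $r=k+1$. Let $j\le k$ and $\varepsilon$ be as in Theorem 5.2. They depend only on the limit polynomial, and not on the member of the sequence. Taking $\theta=\lambda$ and using Theorem 6.2, we obtain
$$\varepsilon\,\bigl(n_1+O(1)\bigr)^j\le\Bigl|\sum_wc_w\,\lambda(w)^j\Bigr|=O(n^{j-1}).$$
This is an inequality of the form (5), a contradiction.

If no constant works in (ii), there is a similar sequence with fixed parities and $r=k_o+1$, in which all differences of partial sums also tend to infinity. Its limit polynomial is the product in Example 4.4. As in (6),
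$$\Bigl|\sum_wc_w\,\lambda(w)^{k_o}\Bigr|=2^{k-k_o}\,k_o!\prod_{n_i\ {\rm odd}}\lambda(w_i),$$
and Theorem 6.2 again gives (5). This contradiction completes the proof. ∎

**8.2.** We finish with two consequences. Recall that the rank of a finite group is the largest rank of its elementary abelian subgroups.

**Corollary 8.2.** *Fix $k$ and a real number $\rho\ge1$. Among the products $S^{n_1}\times\dots\times S^{n_k}$ with $n_1\le\dots\le n_k\le\rho\,n_1$, at most finitely many admit a free action of a finite group of rank greater than $k$.*

*Proof.* For such a product Theorem 8.1 gives $n_1<C_k(\rho n_1)^{1-1/k}$, which bounds $n_1$. ∎

**Corollary 8.3.** *For all but $O(N^{k-1/k})$ of the $N^k$ vectors $(n_1,\dots,n_k)\in\{1,\dots,N\}^k$, the following holds for every prime $p$. The largest $r$ such that $(\mathbb Z/p)^r$ acts freely on $S^{n_1}\times\dots\times S^{n_k}$ equals $k$ if $p=2$, and equals the number of odd $n_i$ if $p$ is odd.*

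*Proof.* These ranks are attained by antipodal maps and by rotations, respectively. The inequality of Theorem 8.1 can fail only if some coordinate is less than $C_kN^{1-1/k}$, which happens for $O(N^{k-1/k})$ vectors. The condition on partial sums fails only on finitely many affine hyperplanes, which contain $O(N^{k-1})$ vectors. ∎
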